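# The Harder–Narasimhan recursion for the Nekrasov genus, with proofs of DT/PT and crepant resolution conjectures for Calabi–Yau fourfolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the K-theoretic invariants of a Calabi–Yau 4 quiver with numerically trivial Euler form satisfy the Harder–Narasimhan recursion exactly, locally over the good moduli space. We deduce the K-theoretic DT/PT vertex conjecture of Cao–Kool–Monavari, the DT/PT₀ vertex conjecture of Bae–Kool–Park, and a K-theoretic refinement of the wall-crossing conjecture of Cao–Toda. We also compute the Nekrasov genus in every stability chamber for the local resolved conifold and for $[\mathbb C^4/\Gamma]$, where $\Gamma$ is any finite subgroup of $SU(2)$ or $SO(3)$.

## 1. Introduction

For a torus character $w$ put $[w]=w^{1/2}-w^{-1/2}$, and put $[\sum n_ww]=\prod[w]^{n_w}$. A bar denotes the dual, and $\operatorname{Exp}$ is the plethystic exponential. Set
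$$\mathsf F=\frac{[y]}{[t_4][y^{1/2}q][y^{1/2}q^{-1}]}=-\frac1{[t_4]}\sum_{n\ge1}[y^n]q^n .$$

The *Nekrasov genus* of a moduli space of pairs $\mathcal O_X\to F$ on a Calabi–Yau fourfold is the equivariant Euler characteristic of the Oh–Thomas sheaf $\widehat{\mathcal O}^{\rm vir}$ [OT], with insertion $[y\,\chi(F)^\vee]$. Cao and Toda [CT1] conjectured a wall-crossing formula for its cohomological limit on $\mathcal O_{\mathbb P^1}(-1,-1,0)$. This is one of several conjectures [CK, CKM1, CKM2, BKP] predicting that the genus obeys the product formulas of threefold Donaldson–Thomas theory.

### Previous results

- Kool and Rennemo [KR] proved Nekrasov's formula for the vertex with no legs.
- Kuhn, Liu and Thimm [KLT] proved the K-theoretic DT/PT vertex correspondence for threefolds. For fourfolds it has been checked to low order [CKM1, BKP, LiH]. Kimura and Noshita [KN] observed that the two vertices are residues of the same integrand.
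- The Cao–Toda conjecture was proved for Joyce–Song pairs [CT2] and checked to low order in other cases [CT1].
- X. Liu [LiX] proved the cohomological formula for $[\mathbb C^4/\mathbb Z_r]$. Thimm [Th] proved the K-theoretic threefold analogue.
- Bojko [Bo] and Bojko–Kuhn–Liu–Thimm [BKLT] proved Joyce-type wall-crossing formulas for fourfolds, valued in a Lie algebra. The latter list the curve and surface counting conjectures as future applications. Karpov and Moreira [KM] derive wall-crossing from non-abelian localization and propose a fourfold extension. We do not use these results.

### New results

**Theorem A** (precise form: Theorem 2.1 and Corollary 2.2). *For a Calabi–Yau 4 quiver with numerically trivial Euler form, the virtual structure sheaves of the moduli stacks satisfy the Harder–Narasimhan identity in the equivariant K-theory of the good moduli spaces. When the associated quantum torus is commutative, crossing a wall $\theta$ multiplies the Nekrasov genus by*
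$$\operatorname{Exp}\Big(-\sum_{\theta(d)=0}[y^d]\,\Omega_d\,x^d\Big),$$
*where $\Omega_d$ depends on neither the stability condition nor the framing.*

Let $S=\mathbb C[z_1,\dots,z_4]$, with the action of $T=\{t_1t_2t_3t_4=1\}$. Let $J\subset S$ be a monomial ideal with $\dim S/J\le2$ and $H^0_{\mathfrak m}(S/J)=0$. Put $H=H^1_{\mathfrak m}(S/J)$ and $K_J=\prod(1-t_i)\cdot\operatorname{ch}J$. For a finite-dimensional $T$-module $V$, put
$$\mathsf w_J(V)=\big[(y-K_J)\bar V+(1-t_4)(1-t_1-t_2-t_3)V\bar V\big].$$

**Theorem B (DT/PT).** *Suppose that the $T$-invariant submodules of $H$ of each finite length form a finite reduced scheme. Then, with explicit signs,*
$$\sum_{V=J/J'}\pm\mathsf w_J(V)\,q^{\dim V}=\operatorname{Exp}\Big(\frac{[t_1t_2][t_1t_3][t_2t_3]}{[t_1][t_2][t_3]}\,\mathsf F\Big)\sum_{V\subset H}\pm\mathsf w_J(V)\,q^{\dim V}.$$
*Here $J'$ runs over monomial ideals of finite colength in $J$, and $V\subset H$ over invariant submodules of finite length. Without the hypothesis, for instance with four legs, the identity holds with the last sum replaced by the virtual integrals over these schemes constructed in §3.*

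This proves the vertex correspondences conjectured in [CKM1] for curves and in [BKP] for surfaces. By the reductions in those papers, it also proves the global toric correspondences stated there and the cohomological vertex conjecture of [CK].

Now let $Y$ be the resolved conifold or $\Gamma\text{-Hilb}(\mathbb C^3)$, with $\Gamma$ a finite subgroup of $SU(2)$ or $SO(3)$. Let $X=Y\times\mathbb C$. The torus $T$ scales the volume form of $Y$ by $\kappa$ and the last coordinate by $t_4=\kappa^{-1}$.

Let $\mathcal R_0=\mathcal O,\mathcal R_1,\dots$ be the tautological bundles, of ranks $\delta_i$. For the conifold they are $\mathcal O,\mathcal O(1)$. Identify a curve class $\beta$ with the vector $(c_1(\mathcal R_i)\cdot\beta)_i$. Put
$$N_0=-\kappa^{3/2}\sum_p(-\kappa)^{-p}\chi(Y,\Omega_Y^p).$$
For $\beta\ne0$, define $N_\beta=N_{-\beta}$ by the table, and as zero in all other cases.

| Geometry | Torus | Class $\beta$ | $N_\beta$ |
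|---|---|---|---|
| conifold | dense torus | $[\mathbb P^1]$ | $1$ |
| $\Gamma\subset SU(2)$ | diagonal, commuting with $\Gamma$ | a positive root | $[t_1t_2]/[t_3]$ |
| $\Gamma\subset SO(3)$ | scalars $t$ | restriction of exactly $2^k$ roots | $(t^{1/2}+t^{-1/2})^{k-1}$ |
| $\mathbb Z_2^2\subset SO(3)$ | diagonal | $\rho_i$ or $\rho_1+\rho_2+\rho_3$ | $1$ |
| | | $\rho_j+\rho_k$, with $\{i,j,k\}=\{1,2,3\}$ | $[\kappa/t_i^2]/[t_i^2]$ |

In the third row, roots of the double cover $\hat\Gamma\subset SU(2)$ are restricted to the representations of $\Gamma$, as in [BG]. In the last two rows, $\rho_i$ is the character of $z_i$.

**Theorem C (all chambers).** *For generic $\theta$, the Nekrasov genera of $\theta$-stable perverse coherent systems on $X$ have generating series*
$$\operatorname{Exp}\Big(-\sum_{n\ge1,\ \theta(n\delta-\beta)<0}\frac{[y^n]}{[t_4]}\,N_\beta\,q^nQ^\beta\Big).$$
*The stable pair, ideal sheaf, and orbifold (or noncommutative) series are*
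$$PT(Q)=\operatorname{Exp}\Big(\mathsf F\sum_{\beta>0}N_\beta Q^\beta\Big),\qquad DT=\operatorname{Exp}(\mathsf FN_0)\,PT(Q),$$
$$DT^{\rm orb}=\operatorname{Exp}(\mathsf FN_0)\,PT(Q)\,PT(Q^{-1}).$$
*For the conifold, the wall-crossing formula on each wall with $\theta(\delta)\neq0$ holds separately over each torus-fixed stable system $I_0$. In particular, the Cao–Toda conjecture is true.*

Theorem C contains the local conifold formula conjectured in [CKM1]. It also contains the stable pair, orbifold and crepant resolution formulas conjectured in [CKM2], and extends the last two to non-abelian groups.

**Scope.** As in [KR], we define invariants through the presentation of a quiver moduli space as the zero locus of an isotropic section. When fixed points are isolated and reduced, these invariants are exactly the signed sums in the cited conjectures. This covers both vertex conjectures, the conifold, abelian orbifolds, and ideal sheaves on their resolutions.

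For non-isolated fixed loci, our statements concern the Oh–Thomas classes of the quiver presentations. This applies to pairs with three or four legs and to non-abelian $\Gamma$. We do not compare those classes with the ones defined by the Atiyah class. We also do not address uniqueness of the signs.

## 2. The Harder–Narasimhan identity

### 2.1 Definitions

Let $T$ be a torus. A *CY4 quiver* is a finite quiver with a character $w_a$ for each arrow, together with finitely many *relations*. A relation $r:i\to j$ consists of

- a character $w_r$;
- a linear combination $\sigma_r$ of paths $i\to j$ of weight $w_r$;
- a linear combination $\tau_r$ of paths $j\to i$ of weight $w_r^{-1}$.

We require $\sum_r\operatorname{tr}(\tau_r\sigma_r)=0$ on every representation. There may be a distinguished vertex $\infty$, in which case we consider only dimension vectors with $d_\infty\le1$. Put
$$h_{ij}=\delta_{ij}-\sum_{a:i\to j}w_a+\sum_{r:i\to j}w_r,\qquad D(d,e)=\prod_{i,j}(\det h_{ij})^{d_ie_j}.$$

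The quiver is *balanced* if $\operatorname{rk}h_{ij}=0$ for all $(i,j)\ne(\infty,\infty)$. Its Euler form is $h_{ij}+\bar h_{ji}$. If the Euler form has rank zero, we can make the quiver balanced by *flipping* relations, that is, by replacing $(\sigma_r,\tau_r,w_r)$ with $(\tau_r,\sigma_r,w_r^{-1})$.

For vector spaces $V_i$ of dimensions $d_i$, put $G_d=\prod GL(V_i)$ and
$$R_d=\bigoplus_{a:i\to j}w_a^{-1}\operatorname{Hom}(V_i,V_j),\qquad P_d=\bigoplus_{r:i\to j}w_r^{-1}\operatorname{Hom}(V_i,V_j).$$
Then $(\sigma,\tau)$ is an isotropic section of $P_d\oplus P_d^*$ over $R_d$. Its *spinor complex*
$$\mathcal S_d=\big(\textstyle\bigwedge^\bullet P_d^*\otimes\mathcal O,\ \iota_\sigma+\tau\wedge\big)$$
is $\mathbb Z/2$-graded and is exact away from the zero locus. The class of such a complex means $[H^0]-[H^1]$.

For a real linear form $\theta$, call $V$ *$\theta$-semistable* if $\theta(V)=0$ and $\theta(V')\le0$ for all subrepresentations $V'$. These representations form an abelian category $\mathcal C_\theta$. Let $p:R_d^\theta\to B_d^\theta$ be the good quotient of the semistable locus. Let $\mathcal M^\theta_d\subset B_d^\theta$ be the image of the zero locus of $(\sigma,\tau)$. After adjoining square roots of characters, define
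$$\mathsf a_d^\theta=D(d,d)^{-1/2}\big[(p_*\mathcal S_d)^{G_d}\big]\in K_0^T(\mathcal M_d^\theta).$$
On a fine moduli space this is $\widehat{\mathcal O}^{\rm vir}$ for a suitable orientation [KR, §2]. Direct sum is a finite morphism, so there is an associative product
$$\alpha*\alpha'=\big(D(d,e)/D(e,d)\big)^{1/2}\oplus_*(\alpha\boxtimes\alpha')$$
on classes $\alpha,\alpha'$ of dimensions $d,e$.

Let $\mu(d)=\eta(d)/|d|$ be a slope function, where $|d|=\sum d_i$. Let $R_d^{\theta,\mu}$ be the locus of $\mu$-semistable objects of $\mathcal C_\theta$. It is the semistable locus for a small perturbation of $\theta$, so its good quotient is projective over $B^\theta_d$. Define $\mathsf a_d^{\theta,\mu}\in K_0^T(\mathcal M_d^\theta)$ as above, using the derived pushforward from $R_d^{\theta,\mu}$.

**Theorem 2.1.** *For a balanced CY4 quiver,*
$$\mathsf a^\theta_d=\sum_{\substack{d^1+\dots+d^l=d,\ \theta(d^k)=0\\ \mu(d^1)>\dots>\mu(d^l)}}\mathsf a^{\theta,\mu}_{d^1}*\dots*\mathsf a^{\theta,\mu}_{d^l}.$$

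The proof uses the weight estimates for local cohomology due to Teleman [Te] and Halpern-Leistner [HL]. The spinor complex lies exactly on the boundary of their vanishing range, so one term survives on each stratum.

*Proof.* We drop the subscript $d$. Apply [Re, §3] to the slope $(\theta+\epsilon\eta)/|\cdot|$ with $\epsilon>0$ small. This stratifies $R^\theta$ by the Harder–Narasimhan types $(d^1,\dots,d^l)$ in the sum. The strata can be removed one at a time, each being closed in the open set $U$ that remains.

Fix a type and write $V=\bigoplus V^k$. Let the cocharacter $\lambda$ act on $V^k$ with weight $-k$. Subscripts will refer to $\lambda$-weights. The stratum is the smooth variety $\Sigma=G\times_{G_{\ge0}}A$. Here $A$ is the preimage of $A_0=\prod R^{\theta,\mu}_{d^k}$ under the projection $\rho:R_{\ge0}\to R_0$. We have $p|_A=p\circ\rho$.

Work locally over $B^\theta$. By the local cohomology triangles, it suffices to construct a natural isomorphism
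$$R\Gamma_\Sigma(U,\mathcal S)^G\cong\Delta\otimes R\Gamma\big(A_0,\boxtimes_k\mathcal S_{d^k}\big)^{G_0},\qquad \Delta=\prod_{k<k'}D(d^k,d^{k'}).\tag{1}$$
Indeed, the right side has coherent cohomology over $B^\theta$, and $D(d,d)^{-1/2}\Delta$ is the total scalar factor in the corresponding $*$-product. The functors used below have finite cohomological dimension and commute with direct limits. We may therefore argue term by term on 2-periodic complexes.

*Step 1.* Let $\mathcal E$ be an equivariant bundle on $\Sigma$ whose $\lambda$-weights along $A_0$ are nonpositive. Then $R\Gamma(\Sigma,\mathcal E)^G$ is computed by the Chevalley–Eilenberg complex
$$R\Gamma\big(A_0,\textstyle\bigwedge^\bullet(\mathfrak g_{>0})^*\otimes\rho_*(\mathcal E|_A)\big)^{G_0}.$$
Both $(\mathfrak g_{>0})^*$ and the fibre coordinates of $\rho$ have negative weights, while $G_0$-invariants have weight zero. So restriction gives an isomorphism
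$$R\Gamma(\Sigma,\mathcal E)^G\cong R\Gamma\big(A_0,(\mathcal E|_{A_0})_0\big)^{G_0}.$$

*Step 2.* Let $\mathcal N$ be the normal bundle of $\Sigma$, of rank $c$. On $A_0$ it equals $R_{<0}/\mathfrak g_{<0}$, so its weights are negative and
$$(P_{<0})^*-\mathcal N^*=\sum_{k<k'}\sum_{i,j}h_{ij}\,V_i^k\otimes(V_j^{k'})^*.$$
The pair $(\infty,\infty)$ does not occur, since $d_\infty\le1$. Balancedness now gives $\operatorname{rk}P_{<0}=c$ and an equivariant isomorphism $\det(P_{<0})^*\otimes\det\mathcal N\cong\Delta$.

*Step 3.* The complex $R\underline\Gamma_\Sigma\mathcal O_U[c]$ is a sheaf. It has an exhaustive increasing filtration with quotients $\operatorname{Sym}^j\mathcal N\otimes\det\mathcal N$, for $j\ge0$. The part of $\bigwedge^\bullet P^*$ of highest weight is $\bigwedge^\bullet P_0^*\otimes\det(P_{<0})^*$. By Step 2, all weights of
$$\mathcal S\otimes\operatorname{Sym}^j\mathcal N\otimes\det\mathcal N$$
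are nonpositive, and they are negative when $j>0$.

On $A_0$ the sections $\sigma$ and $\tau$ are block diagonal. Thus the weight-zero part for $j=0$ is the complex $\Delta\otimes\boxtimes_k\mathcal S_{d^k}$, with parity shifted by $c$. This cancels the shift by $c$ in local cohomology. Step 1 now proves (1). ∎

### 2.2 Framed invariants

Suppose the vertex $\infty$ is present. From now on $d$ and $\theta$ refer to the other vertices, and *framed* means of dimension $(1,d)$. We assume:

1. The $T$-fixed locus of each $\mathcal M^0$, framed or unframed, is finite.
2. $D(d,e)=D(e,d)$ for unframed $d,e$.

By the first assumption, localization defines an Euler characteristic $\chi$ of each class above. Put $y^d=D(\infty,d)/D(d,\infty)$. Fix a character $\varepsilon(d)\in\{\pm1\}$, which amounts to a choice of orientations. Define $\Omega_d$ from the unframed quiver by
$$\sum_d\varepsilon(d)\chi(\mathsf a_d^0)x^d=\operatorname{Exp}\Big(\sum_{d\ne0}\Omega_dx^d\Big).$$

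For framed representations, set $\theta_\infty=-\theta(d)$. Semistability then means that unframed subrepresentations have $\theta\le0$ and unframed quotients have $\theta\ge0$. Put $\theta^\pm=\theta\mp\epsilon(1,\dots,1)$, with $\epsilon>0$ small depending on $d$, and
$$Z^{\theta^\pm}=\sum_d\varepsilon(d)\,\chi\big(\mathsf a^{\theta^\pm}_{(1,d)}\big)x^d.$$
For example, $0^+$-stable means generated by $V_\infty$, and $0^-$-stable means cogenerated by $V_\infty$.

**Corollary 2.2.** *For every $\theta$:*

(a) $\displaystyle \mathcal A_\theta(x):=\sum_{\theta(d)=0}\varepsilon(d)\chi(\mathsf a_d^\theta)x^d=\operatorname{Exp}\Big(\sum_{\theta(d)=0}\Omega_dx^d\Big)$.

(b) $\displaystyle Z^{\theta^+}=Z^{\theta^-}\operatorname{Exp}\Big(-\sum_{\theta(d)=0}[y^d]\Omega_dx^d\Big)$.

(c) $\displaystyle Z^{\theta^-}=Z^{0^-}\operatorname{Exp}\Big(-\sum_{\theta(d)<0}[y^d]\Omega_dx^d\Big)$.

*Suppose that in each dimension only finitely many $T$-fixed $\theta$-stable framed representations satisfy the relations. Then* (b) *also holds for the contributions of the fixed loci with any given framed Jordan–Hölder factor $I_0$.*

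*Proof.* For (a), apply Theorem 2.1 to $\mathcal C_0$ with slope $\theta(d)/|d|$ and take plethystic logarithms. The logarithm of each factor involves only vectors of one slope.

For (b), apply Theorem 2.1 to $\mathcal C_\theta$, for each value of $\theta_\infty$, with the two slopes $\pm d_\infty/|d|$. All unframed objects are semistable of slope zero. The semistable framed objects are the $\theta^\pm$-stable ones. Let $\mathsf z^\pm$ be the sums of their classes, and $\mathsf a$ the sum of the unframed classes. Equating the two expansions gives
$$\mathsf z^+*\mathsf a=\mathsf a*\mathsf z^-.\tag{2}$$
Applying $\chi$ yields $Z^{\theta^+}\mathcal A_\theta(y^{1/2}x)=\mathcal A_\theta(y^{-1/2}x)Z^{\theta^-}$, which is (b).

For (c), apply (b) along $\theta+s(1,\dots,1)$ as $s$ decreases from $+\infty$ to $0$. Each coefficient meets finitely many walls.

For the last assertion, consider the sets of fixed polystable objects $I_0\oplus E$ with given $I_0$. They form a finite partition of the fixed locus into closed subsets. So we may localize (2) and restrict it to one of them. ∎

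### 2.3 Isolated fixed points

For a $T$-fixed stable framed representation, normalize $V_\infty=1$ and put
$$\mathsf h_V=-1+\sum h_{ij}V_i\bar V_j.$$
This is the character of $P^*-\Omega_B$ at $V$, where $B$ is the smooth ambient moduli space. We use the following form of Oh–Thomas localization [OT, Theorem 7.3], [KR, §2]:

> An isolated reduced fixed point $V$ contributes $\pm[\mathsf h_V]$.

More precisely, the derivative of $(\sigma,\tau)$ embeds the tangent space of $B^T$ as an isotropic subspace $K$ of $P^T\oplus(P^T)^*$. If $K$ is not maximal, the contribution and $[\mathsf h_V]$ both vanish. Otherwise the sign is $(-1)^{\operatorname{rk}\mathsf h_V}$ when $K$ and $P^T$ lie in the same family of maximal isotropic subspaces, and the opposite when they do not.

This sign is explicit in the toric examples. There the weights lift to a larger torus for which every $\tau_r\sigma_r$ has one weight $\nu$, with $T=\ker\nu$. The quadratic form pairs coordinates of weights $\nu^k$ and $\nu^{1-k}$. So the summands with $k\ge1$ form a maximal isotropic subspace. Intersecting it with $K$ and with $P^T$ shows that the sign is
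$$(-1)^{\operatorname{rk}\mathsf h_V+\sum_{k\ge1}(\text{coefficient of }\nu^k\text{ in }\mathsf h_V)}.\tag{3}$$

A relation $\infty\to0$ of weight $y$ with $\sigma=\tau=0$ produces the Nekrasov insertion $[y\bar V_0]$. We call it the *Nekrasov relation*. Here $y$ is a character of an additional factor $\mathbb C^*$.

## 3. Proof of Theorem B

We construct a balanced quiver whose unframed part is independent of $J$, and whose two chambers have the required fixed loci.

Since $S/J$ has positive depth, $J$ has a minimal $\mathbb Z^4$-graded resolution
$$0\to F_2\xrightarrow{(r_{bc})}F_1\xrightarrow{(p_{ab})}F_0\to J\to0.$$
Let $a,b,c$ index homogeneous bases of $F_0,F_1,F_2$, with degrees $m_a,m_b,m_c$. Write $\mathbf 1=(1,1,1,1)$. A degree is trivial on $T$ exactly when it lies in $\mathbb Z\mathbf 1$.

**Lemma 3.1.** *The module $F_2^*\otimes F_0$ vanishes in degree $k\mathbf 1$ for $k<0$. Its quotient $\operatorname{Ext}^2(J,S)\otimes J$ vanishes in degree $k\mathbf 1$ for all $k$.*

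*Proof.* The Koszul complex $\bigoplus_{\alpha\in\{0,1\}^4}J_{m-\alpha}$ computes $\operatorname{Tor}(J,\mathbb C)_m$. It is zero if $z^m\notin J$, and exact if $z^{m-\mathbf 1}\in J$. So each basis degree $m$ satisfies $z^m\in J$ and $z^{m-\mathbf 1}\notin J$.

A nonzero element of $F_2^*\otimes F_0$ of degree $k\mathbf 1$ with $k<0$ would give $m_a\le m_c-\mathbf 1$ for some $a,c$. Then $z^{m_c-\mathbf 1}\in J$, a contradiction.

The second module is $\operatorname{Ext}^2(J,J)$. In degree $k\mathbf 1$ with $k\ge0$, the complex $\operatorname{Hom}(F_\bullet,J)$ equals $\operatorname{Hom}(F_\bullet,S[z_1^{-1},\dots,z_4^{-1}])$, because $z^m\in J$ for every basis degree $m$. The latter complex has no higher cohomology, since $J$ becomes free after this localization. ∎

### The quiver

Take vertices $\infty$ and $0$, and write $V=V_0$. The arrows are

- loops $X_1,\dots,X_4$ at $0$, of the same degrees as $z_1,\dots,z_4$;
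- arrows $u_a:\infty\to0$ of degree $m_a$;
- arrows $v_c:0\to\infty$ of degree $\mathbf 1-m_c$.

Lift the monomials in $p_{ab}$ and $r_{bc}$ to words in the $X_i$, and set
$$\sigma_b=\sum_ap_{ab}(X)u_a,\qquad\tau_b=\sum_cv_c\,r_{bc}(X).$$
For $(i,j,k)$ a cyclic permutation of $(1,2,3)$, put $C_i=[X_4,X_i]$ and $C_i'=[X_j,X_k]$. The Jacobi identity gives $\sum\operatorname{tr}C_iC_i'=0$.

Each $\sum_br_{bc}(X)p_{ab}(X)$ lies in the commutator ideal. Therefore
$$\sum_b\tau_b\sigma_b=\sum_{i=1}^3\operatorname{tr}(C_i\phi_i'+C_i'\phi_i),$$
where $\phi_i,\phi_i'$ are linear combinations of paths $w(X)u_av_cw'(X)$, of the same degrees as $C_i,C_i'$. Set $\sigma_i=C_i-\phi_i$ and $\tau_i=C_i'-\phi_i'$.

Call a function $v_cw(X)u_a$ a *meson*. We obtain
$$\sum_b\tau_b\sigma_b+\sum_i\operatorname{tr}\tau_i\sigma_i=\sum_i\operatorname{tr}\phi_i\phi_i'=-\sum_\ell f_\ell g_\ell,$$
where $f_\ell,g_\ell$ are multiples of mesons whose degrees add up to $\mathbf 1$. Add the pairs $(f_\ell,g_\ell)$ as relations $\infty\to\infty$, and add the Nekrasov relation. The result is a CY4 quiver.

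By Lemma 3.1, a meson of degree $k\mathbf 1$ has $k\ge1$. Two such degrees cannot add up to $\mathbf 1$. So **every $f_\ell$ has nontrivial $T$-weight** $w_\ell$. The relations at $\infty$ therefore contribute the same nonzero factor $\pm\prod[w_\ell]$ to every localized term. We divide by it.

Since $\operatorname{rk}F_1+1=\operatorname{rk}F_0+\operatorname{rk}F_2$, flipping $\operatorname{rk}F_2$ of the relations $(\sigma_b,\tau_b)$ makes the quiver balanced. Moreover,
$$\det h_{\infty0}/\det h_{0\infty}=y/\det K_J=y,$$
because $S/J$ has codimension at least two.

### The fixed loci

**Lemma 3.2.** *All mesons vanish on the scheme $(\mathcal M^0_{(1,n)})^T$.*

*Proof.* Those of nontrivial $T$-weight vanish there. For those of degree $k\mathbf 1$, we use induction on $k\ge1$.

The equations $\sigma_i=\tau_i=0$ turn an expression $v_cw(X)[X_i,X_j]w'(X)u_a$ of degree $k\mathbf 1$ into a sum of products of two mesons. In each product, either both factors have nontrivial weight, or both have degrees $k'\mathbf 1$ with $1\le k'<k$. So each product vanishes.

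Evaluation of mesons of degree $k\mathbf 1$ thus factors through $(F_2^*\otimes F_0)_{(k-1)\mathbf 1}$. By $\sigma_b=\tau_b=0$, it factors further through $(\operatorname{Ext}^2(J,S)\otimes J)_{(k-1)\mathbf 1}$. This space is zero by Lemma 3.1. ∎

A semisimple representation with vanishing mesons has $u=v=0$. The $X_i$ then commute, so it is a zero-cycle on $\mathbb C^4$. If it is $T$-fixed, it is supported at the origin. Thus the assumptions of §2.2 hold.

In the chamber $0^+$, the vectors $u_a$ generate $V$. Lemma 3.2 forces $v=0$ on the fixed scheme. The remaining equations say that the $X_i$ commute and that $u$ induces a surjection $J\to V$. So the fixed scheme is $\operatorname{Quot}(J,n)^T$. It consists of the reduced points $J/J'$ [CK, BKP].

In the chamber $0^-$, the same argument gives $u=0$ and makes $V^*$ a quotient of $\operatorname{Ext}^2(J,S)$. By local duality, the fixed scheme parametrizes $T$-invariant submodules $V\subset H^2_{\mathfrak m}(J)=H$.

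After removing the relations at $\infty$, the character $\mathsf h_V$ differs from the argument of $\mathsf w_J(V)$ only by replacing some weights with their inverses. Hence isolated reduced points contribute $\pm\mathsf w_J(V)$, with signs determined by (3).

Corollary 2.2(b), with $\theta=0$ and $\varepsilon=1$, now gives
$$Z^{0^+}=Z^{0^-}\operatorname{Exp}\Big(-\sum_n[y^n]\Omega_nq^n\Big).$$
The $\phi_i$ and $\phi_i'$ vanish on unframed representations, so $\Omega_n$ is independent of $J$. Taking $J=S$ identifies the last factor with the series of $\mathbb C^4$. That series has the stated value by [KR], or by the case $\Gamma=1$ of Theorem C, whose proof does not use this section. This proves Theorem B. ∎

### Comparison with the conjectures

The asymptotic partitions in [CKM1, BKP] determine a saturated monomial ideal $J$. Their DT and PT fixed points are the $J'\subset J$ and $V\subset H$ above. Our hypothesis holds for curves with at most two legs [CK], which is the case conjectured in [CKM1]. It is the standing assumption of [BKP].

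Let $Z$ be the character of the sheaf at a fixed point. Their vertex character on $T$ is $Z+\bar Z-\prod(1-t_i)Z\bar Z$, plus terms depending only on the asymptotics. Replacing $Z=\operatorname{ch}(S/J)$ by $Z+V$ changes it by
$$K_J\bar V+\bar K_JV-\textstyle\prod(1-t_i)\,V\bar V.$$
The insertion changes by the factor $[y\bar V]$. So their weight is $\pm\mathsf w_J(V)q^{\dim V}$ times the weight of $S/J$, on both sides. Theorem B is therefore the conjectured identity.

## 4. Lifting from dimension three

Let $\mathsf Q$ be a symmetric quiver with Euler form $\chi_{\mathsf Q}$. Let $W$ be a potential of weight $\kappa\ne1$, with Jacobi algebra $\Lambda$. Assume that $\Lambda$ has finitely many $T$-fixed semisimple modules in each dimension.

Add a loop $c_i$ of weight $t_4=\kappa^{-1}$ at every vertex. For each arrow $a:i\to j$ of $\mathsf Q$, take the relation
$$\sigma_a=c_ja-ac_i,\qquad\tau_a=\partial W/\partial a.$$
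Isotropy is the gauge invariance of $\operatorname{tr}W$. The representations satisfying the relations are the $\Lambda[c]$-modules. Finally, add an arrow $u:\infty\to0$ of weight $1$ and the Nekrasov relation.

This quiver is balanced, with $D(d,e)=t_4^{-\chi_{\mathsf Q}(d,e)}$ and $y^d=y^{d_0}$. On a fixed simple module, $c$ is a scalar of nontrivial weight, hence zero. So §2.2 applies, and $Z^{0^-}=1$. We choose $\varepsilon(d)=(-1)^{\chi_{\mathsf Q}(d,d)}$, which is a character because $\mathsf Q$ is symmetric. Put
$$\omega_d=[t_4]\,\Omega_d.$$

For $\theta(d)=0$, let $\mathrm{JS}_d^\theta$ be the space of $\theta^+$-stable framed $\Lambda$-modules. It is the critical locus of $\operatorname{tr}W$ in the smooth space $B'$ of stable framed representations of $\mathsf Q$. It has the usual threefold sheaf $\widehat{\mathcal O}^{\rm vir}$, with $T^{\rm vir}=T_{B'}-\kappa^{-1}\Omega_{B'}$.

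**Proposition 4.1.** *We have*
$$\sum_{\theta(d)=0}(-1)^{d_0}\chi(\mathrm{JS}_d^\theta,\widehat{\mathcal O}^{\rm vir})\,x^d=\operatorname{Exp}\Big(-\sum_{\theta(d)=0}\frac{[\kappa^{d_0}]}{[\kappa]}\,\omega_dx^d\Big).$$
*With $f$ framing arrows of arbitrary weights, the same holds with $d_0$ replaced by $fd_0$.*

*Proof.* Restrict Corollary 2.2(b) to dimension vectors with $\theta(d)=0$. There $Z^{\theta^-}=1$, since the unframed part of a representation destabilizes it.

Set $y=t_4$, and replace the zero section in the Nekrasov relation by $c_0u$. This changes only the differential of a Koszul tensor factor, so it does not change $\chi$.

Now $\sigma=0$ says that $(c_i)$, extended by $c_\infty=0$, is an endomorphism of a stable framed representation. Hence $c=0$. So the support lies in the open set where the representation remains stable after forgetting $c$. This open set is the total space of the adjoint bundle $\mathfrak g$ over $B'$.

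There $\sigma$ is the infinitesimal gauge action. It is an injective bundle map with cokernel $T_{B'}$, up to the twist by $t_4$. Pushing forward to $B'$ and taking the cohomology of $\iota_\sigma$ leaves the complex $(\bigwedge^\bullet(t_4\Omega_{B'}),\,d\operatorname{tr}W\wedge)$. The normalizing factor is $t_4^{-\dim B'/2}$. By Koszul self-duality, the normalized class is $(-1)^{\dim B'}\widehat{\mathcal O}^{\rm vir}$. Since $\dim B'=d_0-\chi_{\mathsf Q}(d,d)$, the formula follows.

For several framing arrows, use one relation $c_0u$ for each arrow $u$. ∎

We use the following standard fact. For a perfect obstruction theory with projective fixed scheme, $\chi(\widehat{\mathcal O}^{\rm vir})$ depends only on the fixed scheme and the equivariant K-class of $T^{\rm vir}$ on it. This follows from localization, virtual Riemann–Roch [FG] and Siebert's formula [Si].

Suppose $\mathsf Q$ has one vertex, with loop weights $w_1,\dots,w_m$ in an open half-space. Then $(B')^T$ is proper. So $\chi(\bigwedge^\bullet(t_4\Omega_{B'}))$ can be computed without the differential, and $\omega_r$ depends only on $\kappa$ and the $w_j$. We write it as $\omega_r(w_1,\dots,w_m)$.

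**Lemma 4.2.** *If there is no $T$-fixed $\theta$-stable $\Lambda$-module, then $\omega_d=0$ whenever $\theta(d)=0$. Suppose instead that there is exactly one, $M$, of dimension $e$ with $e_0>0$. Suppose the weights $w_j$ of $\operatorname{Ext}^1(M,M)^*$ lie in an open half-space. Then $\omega_{re}=\omega_r(w_1,\dots,w_m)$, and all other $\omega_d$ with $\theta(d)=0$ vanish.*

*Proof.* Since $T$ is connected, the summands of a fixed polystable module are fixed. Corollary 2.2(a) and localization give the vanishing statements. Also, every fixed point of $\mathrm{JS}^\theta_{re}$ lies over $M^{\oplus r}$.

Choose an equivariant structure on $M$. Choose a $T$-stable complement $E$ to the tangent space of its orbit in the representation space of $\mathsf Q$. A Luna slice at $M^{\oplus r}$ is $M\otimes1+E\otimes\operatorname{End}\mathbb C^r$. It identifies the formal neighbourhood of the fibre of $B'$ over $M^{\oplus r}$ with that of the nilpotent fibre for the quiver with loops $E^*$ and $e_0$ framing arrows [ER, §4].

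On the slice, $\operatorname{tr}W$ is the trace of a potential of weight $\kappa$, independent of $r$ and without terms of degree less than two. Its Hessian has kernel $\operatorname{Ext}^1_\Lambda(M,M)$. Completing squares order by order, as in [DWZ], equivariantly splits off the nondegenerate quadratic part. What remains is a potential in variables of weights $w_j$. It is a polynomial by the half-space assumption.

The variables that were split off affect neither the critical scheme nor the class of $T^{\rm vir}$. So the two framed moduli spaces have the same fixed schemes and virtual tangent classes. Now apply Proposition 4.1 to both. ∎

**Lemma 4.3.** *In the following cases, the listed invariants are the only nonzero ones.*

1. *No loops:* $\omega_1=1$.
2. *One loop of weight $w$:* $\omega_1=[\kappa/w]/[w]$.
3. *Two loops of weights $a,b$, with $\kappa=a^2b$:* $\omega_1=\dfrac{[a^2][ab]}{[a][b]}$ *and* $\omega_2=\dfrac{[\kappa/b^2]}{[b^2]}$.

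*Proof.* Use Proposition 4.1 with $\theta=0$. In case 1 the left side is $1-x$. In case 2 it is $\sum_r(-x)^r\prod_{i=1}^r[\kappa/w^i]/[w^i]$, and the $q$-binomial theorem gives the claim.

In case 3, call the loops $\xi,\zeta$ and take $W=\xi^2\zeta$. The Jacobi algebra has basis $\zeta^i,\xi\zeta^i$, and these have distinct weights. So the fixed points are isolated and reduced, with
$$V=\frac{1-b^m}{1-b}+a\,\frac{1-b^n}{1-b},\qquad l=m-n\ge0.$$
Put $p=a^{-1}$. Then
$$T^{\rm vir}=V-\kappa^{-1}\bar V-(1-b^{-1})(1-p+p^2)V\bar V=\frac{g(m,n)-g(0,0)}{1-b},$$
where
$$g=p^3b^m+p^2b^n+p^{-1}b^{-m}+b^{-n}-(1-p+p^2)(pb^l+p^{-1}b^{-l}).$$
Write $(u)_n=(u;b)_n$ and $z=-x$. Summing $z^{m+n}/[T^{\rm vir}]$ gives
$$\sum_{l\ge0}\frac{(p^2)_l(b/p)_l}{(p)_l(b)_l}\,z^l\;{}_2\phi_1(p^3b^l,p^2;pb^{l+1};b,\kappa z^2).$$
Apply Heine's transformation
$${}_2\phi_1(A,B;C;b,s)=\frac{(ABs/C)_\infty}{(s)_\infty}\,{}_2\phi_1(C/A,C/B;C;b,ABs/C).$$
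The sum becomes
$$\frac{(p^2z^2)_\infty}{(\kappa z^2)_\infty}\sum_{m\ge n\ge0}\frac{p^n\,(b/p)_m(b/p^2)_n}{(b)_l(b)_n(pb^{l+1})_n}\cdot\frac{p^n(p^2)_l}{(p)_l}\,z^{m+n}.$$
The factor after the dot is the Macdonald polynomial $P_{(m,n)}(z,pz;b,p)$. The Kaneko–Macdonald binomial theorem [Ka] in two variables states
$$\sum_{m\ge n\ge0}\frac{p^n(A)_m(A/p)_n}{(b)_l(b)_n(pb^{l+1})_n}P_{(m,n)}(s_1,s_2;b,p)=\prod_{i=1}^2\frac{(As_i)_\infty}{(s_i)_\infty}.$$
Taking $A=b/p$, our series equals
$$\frac{(p^2z^2)_\infty(bz/p)_\infty(bz)_\infty}{(\kappa z^2)_\infty(z)_\infty(pz)_\infty}=\operatorname{Exp}\Big(-\frac{(1+p)(1-b/p)}{1-b}\,x+\frac{(1+\kappa)(1-b^2/\kappa)}{1-b^2}\,x^2\Big).$$
Here we used $(-u;b)_\infty=(u^2;b^2)_\infty/(u;b)_\infty$. The exponent is $-\omega_1x-\frac{[\kappa^2]}{[\kappa]}\omega_2x^2$, with the claimed values. ∎

## 5. Proof of Theorem C

The bundle $\mathcal R=\bigoplus\mathcal R_i$ is globally generated and tilting. Its endomorphism algebra $\Lambda$ is a 3-Calabi–Yau Jacobi algebra of a symmetric quiver. In the quotient case, $\Lambda$ is Morita equivalent to $\mathbb C[z_1,z_2,z_3]\rtimes\Gamma$ [BKR, Gi].

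The functor $\Phi=R\operatorname{Hom}(\mathcal R,-)$ identifies perverse coherent sheaves on $Y$ with $\Lambda$-modules, and those on $X$ with $\Lambda[c]$-modules [VdB]. An object with curve class $\beta$ and Euler characteristic $n$ has dimension vector $d=n\delta-\beta$. We write $x^d=q^nQ^\beta$.

The Calabi–Yau bimodule resolution shows that $h_{ij}+\bar h_{ji}$ is the equivariant Euler form of $X$. Hence the weights of §2.3 are those of [CKM1, CKM2], and their cohomological limits are those of [CT1].

By Corollary 2.2(c), the first formula of Theorem C amounts to
$$\omega_{n\delta-\beta}=N_\beta\qquad(n\ge1).\tag{4}$$
To compute $\omega_d$, choose $\theta$ whose rational kernel is exactly $\mathbb Qd$.

### 5.1 The class $\beta=0$

Choose $\theta_i>0$ for $i\ne0$. Since $\mathcal R$ is globally generated, each $\Phi(\mathcal O_p)$, $p\in Y$, is cogenerated at vertex $0$. It is therefore $\theta$-stable.

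There is no other stable module $E$, by an argument from [BKR]. Stability and Serre duality would give $\operatorname{Ext}^i(E,\Phi\mathcal O_p)=0$ for all $p$ and all $i\ne1,2$. Then $\Phi^{-1}E$ would locally be a two-term complex of bundles, so its support would contain a divisor. But its support is proper, hence of dimension at most one.

Thus $\mathrm{JS}^\theta_{n\delta}=\operatorname{Hilb}^nY$, with the usual virtual tangent class. Okounkov's theorem [Ok, Theorem 3.3.6] gives
$$\sum_n\chi(\operatorname{Hilb}^nY,\widehat{\mathcal O}^{\rm vir})(-q)^n=\operatorname{Exp}\Big(-N_0\sum_{n\ge1}\frac{[\kappa^n]}{[\kappa]}q^n\Big).$$
Only its toric case is needed. Indeed, the components of $Y^T$ are points and projective lines, so deformation to the normal cone of $Y^T$ replaces $Y$ by a union of toric threefolds. Proposition 4.1 now gives (4) for $\beta=0$.

From now on $\theta(\delta)\ne0$.

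### 5.2 The conifold

By [NN, §3], a stable module exists only in dimension $(n,n\pm1)$, and there it is unique. It is a shift of a line bundle on the $(-1,-1)$-curve in $Y$ or in its flop, so it is rigid. Lemmas 4.2 and 4.3 give (4).

### 5.3 Subgroups of $SU(2)$

Let $\Pi$ be the preprojective algebra of an affine Dynkin diagram. Let $\hat\theta$ be a linear form which is nonzero on the imaginary root. We use two known facts:

- Finite-dimensional $\Pi$-modules satisfy 2-Calabi–Yau duality, and their Euler form is the Cartan form.
- Every positive root killed by $\hat\theta$ is the dimension vector of a $\hat\theta$-semistable module (see [BS]).

The Cartan form is even and positive definite on the rational kernel of $\hat\theta$. So every stable module is rigid, and its dimension vector is a real root. Distinct stable modules have nonpositive pairing, so their dimension vectors are linearly independent. With the second fact, we obtain:

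$(*)$ *The stable modules correspond bijectively to the simple roots of the finite root system in $\ker\hat\theta$.*

For $\Gamma\subset SU(2)$ we have $\Lambda=\Pi[z_3]$, and $z_3$ kills every fixed stable module. By $(*)$, there is one such module $M$ if the ray of $d$ contains a real root, and none otherwise. We have $\operatorname{Ext}^1_\Lambda(M,M)^*=t_3$. Lemmas 4.2 and 4.3 give (4).

### 5.4 Subgroups of $SO(3)$

Let $\Pi$ be the preprojective algebra of $\hat\Gamma$, with arrows of weight $t^{1/2}$. Call a vertex *even* if its representation factors through $\Gamma$, and *odd* otherwise. Every edge joins an even vertex to an odd one. Let $\mathsf e$ be the sum of the even idempotents. Then
$$\mathsf e\Pi\mathsf e=\Lambda/(f),\qquad f=z_1^2+z_2^2+z_3^2,$$
because $\mathbb C^2/\{\pm1\}$ is the quadric cone. The central element $f$ kills every fixed stable $\Lambda$-module.

*Stable modules.* Extend $\theta$ by zero on the odd vertices to obtain $\hat\theta$. The odd vertex simples $L_j$ are $\hat\theta$-stable. The functor $E\mapsto\mathsf eE$ is the quotient by the Serre subcategory they generate, and it preserves and reflects semistability. So the stable $\Lambda/(f)$-modules correspond to the remaining stable $\Pi$-modules.

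The rational kernel of $\hat\theta$ has rank one more than the number of odd vertices. By $(*)$, there is at most one remaining module $\hat M$. It exists exactly when some root restricts to a positive multiple of $d$. Put $M=\mathsf e\hat M$. By uniqueness, it is $T$-fixed.

The $L_j$ are mutually orthogonal. So the Dynkin component containing $\hat M$ is a star with $k\le3$ leaves, of type $A_1,A_2,A_3$ or $D_4$. Exactly $2^k$ roots restrict to $\dim M$. The only root restricting to a larger multiple is the highest root of $D_4$, which restricts to $2\dim M$.

*Self-extensions.* We claim that
$$\operatorname{Ext}^1_\Lambda(M,M)^*=\begin{cases}t^2&k=0,\\(k-1)\,t&k\ge1.\end{cases}\tag{5}$$

Let $E=\Pi\mathsf e\otimes_{\mathsf e\Pi\mathsf e}M$. By adjunction, $\operatorname{Hom}(E,L_j)=\operatorname{Ext}^1(E,L_j)=0$. So $E$ is the universal extension of $\hat M$ by the $L_j$.

The module $\operatorname{Tor}_1(\Pi\mathsf e,M)$ is killed by $\mathsf e$, so it has no nonzero map to $\hat M$. Therefore $\operatorname{Ext}^1_{\Lambda/(f)}(M,M)=\operatorname{Ext}^1_\Pi(E,\hat M)$. Since $\hat M$ is rigid, this is the kernel of the Yoneda product
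$$\bigoplus_j\operatorname{Ext}^1(\hat M,L_j)\otimes\operatorname{Ext}^1(L_j,\hat M)\to\operatorname{Ext}^2(\hat M,\hat M).$$
By duality, each of the $k$ nonzero summands maps isomorphically onto the target. So the dual of the kernel has character $\max(k-1,0)\,t$.

The action of $f$ on an extension gives an exact sequence
$$0\to\operatorname{Ext}^1_{\Lambda/(f)}(M,M)\to\operatorname{Ext}^1_\Lambda(M,M)\to t^{-2}.$$
Hence $\operatorname{Ext}^1_\Lambda(M,M)^*=\max(k-1,0)\,t+\gamma t^2$, with $\gamma\in\{0,1\}$.

To find $\gamma$, write $\langle E,E'\rangle=\sum(-1)^i\operatorname{ch}\operatorname{Ext}^i(E,E')^*$. Let $\mathsf C$ be the adjacency matrix of the affine diagram. By the Koszul resolutions, this form has matrix $1+t-t^{1/2}\mathsf C$ for $\Pi$. For $\Lambda$, its matrix is the even block of $(1-t)\big((1+t)^2-t\mathsf C^2\big)$, because $\mathbb C^3=\mathbb C^2\otimes\mathbb C^2-1$. Expanding both sides gives
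$$\langle M,M\rangle_\Lambda=(1-t)\Big((1+t)\langle\hat M,\hat M\rangle_\Pi-\sum_j\langle\hat M,L_j\rangle_\Pi\langle L_j,\hat M\rangle_\Pi\Big).$$
The right side equals
$$(1-t)\big((1+t)^2-kt\big)=1-(k-1)t+(k-1)t^2-t^3.$$
By 3-Calabi–Yau duality, $\max(k-1,0)-\gamma=k-1$. This proves (5).

*Conclusion.* Apply Lemmas 4.2 and 4.3 with $\kappa=t^3$. They give $\omega_{\dim M}=([t^2]/[t])^{k-1}$. When $k=3$, they also give $\omega_{2\dim M}=[t]/[t^2]$. All other invariants on the ray vanish.

Thus, in every case, $\omega_d=(t^{1/2}+t^{-1/2})^{j-1}$ when $2^j$ affine roots restrict to $d$, and $\omega_d=0$ when none does. Affine roots restricting to $n\delta-\beta$ correspond bijectively to finite roots restricting to $\beta$. This proves (4) for the scalar torus.

For $\Gamma=\mathbb Z_2^2$ there is one odd vertex, so $k\le1$. We have $k=0$ exactly when $\pm\beta=\rho_j+\rho_k$. In that case the unique self-extension is detected by $f$, hence by one of the central elements $z_l^2$. For the diagonal torus it therefore has dual weight $t_l^2$, and $\omega_d=[\kappa/t_l^2]/[t_l^2]$.

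Exchanging $z_j$ and $z_k$ fixes $d$, and $\omega_d$ is independent of $\theta$. So $\omega_d$ is symmetric in $t_j,t_k$, which forces $l=i$. This completes the proof of (4).

### 5.5 The geometric chambers

The chamber $0^+$ parametrizes cyclic modules. It gives the orbifold or noncommutative Hilbert schemes, and all dimension vectors contribute to its series.

Now take $\theta$ as in §5.1. For a compactly supported sheaf $F$ we have $\theta(F)\le0$, with equality exactly when $F$ is zero-dimensional. We recall from [NN] why $\theta^+$ and $\theta^-$ give ideal sheaves and stable pairs.

The sheaves in the perverse heart are the globally generated ones. For a compactly supported perverse $F$, the sheaf $\mathcal H^{-1}(F)$ is zero or pure of dimension one [VdB]. If $(F,s)$ is $\theta$-semistable, the subobject $\mathcal H^{-1}(F)[1]$ must vanish, so $F$ is a sheaf. Its zero-dimensional subsheaves are then perverse subobjects, and $\operatorname{coker}s$ is a perverse quotient. Hence $\theta^+$-stability forces $s$ to be surjective. Likewise, $\theta^-$-stability forces $F$ to be pure and $\operatorname{coker}s$ to be zero-dimensional.

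Conversely, in either case $F$ is globally generated, and its perverse subobjects are sheaves. For any perverse quotient $F''$ killing $s$, the sheaf $\mathcal H^0(F'')$ is a quotient of $\operatorname{coker}s$. The stability inequalities follow.

Corollary 2.2 and (4) now give the three displayed formulas in Theorem C.

### 5.6 The Cao–Toda conjecture

Let $\theta$ lie on the conifold wall with stable dimension vector $(k,k\mp1)$. The fixed loci in the adjacent chambers are finite and reduced [CT1]. So the last assertion of Corollary 2.2 applies. For every fixed $\theta$-stable system $I_0$, the ratio of the two fixed-point sums over $I_0$ is
$$\operatorname{Exp}\Big(-\frac{[y^k]}{[t_4]}\,q^kQ^{\pm1}\Big).$$

Substitute exponentials for the torus characters, with $y=e^{sm}$ and $t_4=e^{s\lambda_3}$, and let $s\to0$. Each $\mathsf h_V$ has rank zero, so $[\mathsf h_V]$ tends to its equivariant Euler class. Up to sign, this is the Cao–Toda weight. The ratio tends to
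$$(1-q^kQ^{\pm1})^{km/\lambda_3},$$
which is their conjectured formula. This completes the proof of Theorem C. ∎

## References

- [BG] J. Bryan, A. Gholampour, *The quantum McKay correspondence for polyhedral singularities*, Invent. Math. 178 (2009).
- [BKLT] A. Bojko, N. Kuhn, H. Liu, F. Thimm, *Wall-crossing for equivariant DT4 invariants*, arXiv:2608.23515.
- [BKP] Y. Bae, M. Kool, H. Park, *Counting surfaces on Calabi–Yau 4-folds II*, arXiv:2402.06526.
- [BKR] T. Bridgeland, A. King, M. Reid, *The McKay correspondence as an equivalence of derived categories*, J. Amer. Math. Soc. 14 (2001).
- [Bo] A. Bojko, *Wall-crossing for Calabi–Yau fourfolds: framework, tools, and applications*, arXiv:2507.05922.
- [BS] G. Bellamy, T. Schedler, *Symplectic resolutions of quiver varieties*, Selecta Math. 27 (2021).
- [CK] Y. Cao, M. Kool, *Curve counting and DT/PT correspondence for Calabi–Yau 4-folds*, arXiv:1903.12171.
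- [CKM1] Y. Cao, M. Kool, S. Monavari, *K-theoretic DT/PT correspondence for toric Calabi–Yau 4-folds*, arXiv:1906.07856.
- [CKM2] Y. Cao, M. Kool, S. Monavari, *A Donaldson–Thomas crepant resolution conjecture on Calabi–Yau 4-folds*, arXiv:2301.11629.
- [CT1] Y. Cao, Y. Toda, *Counting perverse coherent systems on Calabi–Yau 4-folds*, arXiv:2009.10909.
- [CT2] Y. Cao, Y. Toda, *Tautological stable pair invariants of Calabi–Yau 4-folds*, arXiv:2009.03553.
- [DWZ] H. Derksen, J. Weyman, A. Zelevinsky, *Quivers with potentials and their representations I*, Selecta Math. 14 (2008).
- [ER] J. Engel, M. Reineke, *Smooth models of quiver moduli*, Math. Z. 262 (2009).
- [FG] B. Fantechi, L. Göttsche, *Riemann–Roch theorems and elliptic genus for virtually smooth schemes*, Geom. Topol. 14 (2010).
- [Gi] V. Ginzburg, *Calabi–Yau algebras*, arXiv:math/0612139.
- [HL] D. Halpern-Leistner, *The derived category of a GIT quotient*, J. Amer. Math. Soc. 28 (2015).
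- [Ka] J. Kaneko, *q-Selberg integrals and Macdonald polynomials*, Ann. Sci. École Norm. Sup. 29 (1996).
- [KLT] N. Kuhn, H. Liu, F. Thimm, *The 3-fold K-theoretic DT/PT vertex correspondence holds*, arXiv:2311.15697.
- [KM] I. Karpov, M. Moreira, *Generalized K-theoretic invariants and wall-crossing via non-abelian localization*, arXiv:2512.22360.
- [KN] T. Kimura, G. Noshita, *The 4-fold Pandharipande–Thomas vertex and Jeffrey–Kirwan residue*, arXiv:2508.12128.
- [KR] M. Kool, J. V. Rennemo, *Proof of a magnificent conjecture*, arXiv:2507.02852.
- [LiH] H. Liu, *The 4-fold Pandharipande–Thomas vertex*, arXiv:2306.12923.
- [LiX] X. Liu, *Donaldson–Thomas invariants of $[\mathbb C^4/\mathbb Z_r]$*, arXiv:2507.21582.
- [NN] K. Nagao, H. Nakajima, *Counting invariant of perverse coherent sheaves and its wall-crossing*, arXiv:0809.2992.
- [Ok] A. Okounkov, *Lectures on K-theoretic computations in enumerative geometry*, arXiv:1512.07363.
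- [OT] J. Oh, R. P. Thomas, *Counting sheaves on Calabi–Yau 4-folds, I*, arXiv:2009.05542.
- [Re] M. Reineke, *The Harder–Narasimhan system in quantum groups and cohomology of quiver moduli*, Invent. Math. 152 (2003).
- [Si] B. Siebert, *Virtual fundamental classes, global normal cones and Fulton's canonical classes*, in *Frobenius Manifolds*, Vieweg (2004).
- [Te] C. Teleman, *The quantization conjecture revisited*, Ann. of Math. 152 (2000).
- [Th] F. Thimm, *K-theoretic Donaldson–Thomas theory of $[\mathbb C^2/\mu_r]\times\mathbb C$ and factorization*, arXiv:2404.15820.
- [VdB] M. Van den Bergh, *Three-dimensional flops and noncommutative rings*, Duke Math. J. 122 (2004).
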